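\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OB}{\mathcal{O}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\eu}{\mathrm{e}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Pencils without round singularities]{Pencils without round singularities \\ and near-symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The round singular circle of a simplified broken Lefschetz pencil can be replaced by a point. We show that every closed near-symplectic $4$-manifold admits a pencil which is Lefschetz away from one isolated critical point, together with a compatible closed $2$-form that vanishes only at that point. If the intersection form is indefinite, the manifold admits an achiral Lefschetz pencil, with at most two negative nodes when $b_2\geq 3$ or $b_1\leq 1$. A closed oriented $4$-manifold admits an achiral Lefschetz fibration of genus at least two over the sphere if and only if it is indefinite. For definite manifolds we give an exact criterion for the existence of achiral pencils with positive base points, and a new obstruction.
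\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Auroux, Donaldson and Katzarkov \cite{ADK} carried Donaldson's pencils \cite{D} over from symplectic to near-symplectic $4$-manifolds, that is, to all closed oriented $4$-manifolds with $b^+>0$. The price is a collection of fold circles, across which the genus of the fiber jumps. Baykur showed that one circle is enough: after passing to a cohomologous near-symplectic form, there is a compatible \emph{simplified} broken Lefschetz pencil \cite[Theorem 2.6]{B1}. Broken fibrations were then found on all closed oriented $4$-manifolds \cite{B2,L,AK}. The most precise statements known to us are those of Baykur and Saeki \cite{BS}, who obtain connected fibers, an embedded round image and a prescribed nonempty round locus. Our goal is to dispense with the round locus.

The classical way to do so is to allow nodes of the wrong orientation, which gives \emph{achiral} Lefschetz fibrations and pencils. Much less has been known about their existence. Gompf and Stipsicz found the obstruction $1-b_1+b_2\geq 0$ for definite manifolds \cite[Theorem 8.4.13]{GS}, and Scorpan suggested that there are others \cite{Sc}. Etnyre and Fuller proved that an achiral fibration exists after surgery on a circle, hence on $X\#S^2\times S^2$ when $X$ is simply connected \cite{EF}. Gay and Kirby avoided the surgery by using round singularities as well \cite{GK}. Funar asks which $4$-manifolds fiber even with arbitrary cone-like isolated singularities \cite{Fu}.

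Our main result, Theorem \ref{main}, says that on every near-symplectic $4$-manifold, and in every rational class of positive square, there is a closed $2$-form which is symplectic away from a single point, and a compatible pencil which is Lefschetz away from that point. The exceptional point is a cone on a fibered link. If the manifold is indefinite, the cone point can be replaced by negative nodes. When $b_2\geq 3$, their number can be any positive integer of the correct parity, so one or two suffice, and this is optimal for nonsymplectic manifolds. Theorem \ref{fibration} says that a closed oriented $4$-manifold admits an achiral Lefschetz fibration of genus at least two over $S^2$ if and only if it is indefinite. No surgery or blow-up is needed, and the fundamental group is arbitrary. Eliashberg and Murphy constructed symplectic forms with one conical singularity on $4$-manifolds with nonempty overtwisted boundary \cite{EM}; the form in Theorem \ref{main} is a counterpart for closed $4$-manifolds.

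We follow the scheme of \cite{EF,GK}: cut the manifold into a concave and a convex piece, and match the open books on the common boundary using the theorems of Eliashberg and Giroux. The difficulty is to stabilize the open book of the concave piece, and Gay and Kirby use round handles for this. In Section \ref{topology} we give two ways of stabilizing without them. One doubles the degree of the pencil, an operation studied for symplectic pencils in \cite{AuK,Sm}. The other cancels a positive base point against a negative one. In Section \ref{constructions} we use the first to build pencils and the second to build fibrations.

In Section \ref{applications} we construct the $2$-forms and prove the main theorem. We also characterize the manifolds with an achiral pencil having positive base points and $q\geq 1$ negative nodes (Theorem \ref{criterion}), and give a near-symplectic manifold that passes the test of Gompf and Stipsicz but has no achiral pencil (Example \ref{fake}). Our results have two limitations. As in \cite{D} and \cite[Theorem 2]{ADK}, the class of the form is rational and the fiber represents a multiple of it. For definite manifolds, our criterion involves the genera of embedded surfaces, and we cannot always decide whether it holds.

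\section{Background}

All manifolds are smooth and oriented, and $X$ is a closed connected $4$-manifold with Euler characteristic $\eu$ and signature $\sigma$. We identify $H_2(X;\Z)$ with $H^2(X;\Z)$, and write $\nu A$ for a regular neighborhood of $A$.

\subsection{Pencils with isolated singularities. }
A \emph{pencil} is a map $f\colon X\setminus B\to S^2$, modeled on $(z,w)\mapsto[z:w]$ at each point of the finite set $B$, with finitely many critical points, each a node or a cone point. A \emph{node} is modeled on $(z,w)\mapsto zw$. Nodes and base points are \emph{positive} or \emph{negative} according as the chart preserves or reverses orientation. The fibers include $B$ and are oriented as preimages. A pencil without cone points is an \emph{achiral Lefschetz pencil}, or \emph{fibration} if $B=\emptyset$. Its fibers are connected \cite[\S8.1]{GS}. A pencil is \emph{allowable} if, in each fiber, every component of the complement of the critical points contains a base point.

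To define a cone point, represent an open book on $S^3$ by a smooth map $\theta=Re^{i\varphi}\colon S^3\to\C$. Here $\varphi$ is the fibration, and $R$ is the radial coordinate near the binding, is radially nondecreasing on a tube around the binding, and is constant outside that tube. Put $\kappa(r)=e^{-1/r^2}$. A \emph{cone point} is modeled on
\[ rx\longmapsto \kappa(r)\,\theta(x),\qquad r\geq 0,\ x\in S^3 . \]
This map is smooth, and its only critical point is the origin (cf.\ \cite{KN,Fu}).

An achiral pencil determines an almost complex structure away from its negative nodes and negative base points. This gives a spin$^c$ structure $\s_f$, with Chern class $c_f$. Suppose that there are $n_\pm$ base points of each sign and $q$ negative nodes, and let $\Sigma$ be a regular fiber. At regular points $TX=\ker df\oplus f^*TS^2$, and the radial field trivializes $\ker df$ near $B$. Hence
\begin{equation}\label{adj}
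\Sigma^2=n_+-n_-,\qquad c_f\cdot\Sigma=\chi(\Sigma)-n_+-n_-+2\Sigma^2 .
\end{equation}
We also have \cite[\S8.4]{GS}
\begin{equation}\label{hopf}
c_f^2=2\eu+3\sigma-4(q+n_-).
\end{equation}
For the Chern class $c$ of any spin$^c$ structure on $X$ and an embedded surface $F$, set
\[ q(c)=\tfrac14(2\eu+3\sigma-c^2),\qquad d_c(F)=\chi(F)+F^2-c\cdot F . \]
Then $d_c(F)$ is even, and $q(c)\equiv 1-b_1+b^+\pmod 2$ because $c^2\equiv\sigma\pmod 8$.

\subsection{Open books and contact structures. }
An open book $\OB=(P,\phi)$ supports a contact structure, whose homotopy class we call the plane field of $\OB$. To \emph{stabilize} $\OB$ along an arc $a\subset P$ is to plumb a positive or negative Hopf band along $a$. A \emph{stabilization} is the result of finitely many such steps. We use four known facts.

\begin{itemize}
\item[(F1)] Each homotopy class of plane fields on a closed $3$-manifold contains a unique overtwisted contact structure up to isotopy \cite{El}. On $S^3$ the classes are distinguished by $d_3\in\Z+\frac12$. The boundary sum of $q\geq1$ negative Hopf bands supports the overtwisted structure with $d_3=q-\frac12$ \cite{Go,EF}.
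\item[(F2)] Open books supporting isotopic contact structures have isotopic positive stabilizations \cite{Gi,BHH}. If $\OB$ supports $\xi$, any Legendrian link in $\xi$ can be placed on a page of a positive stabilization of $\OB$, with each component homologically nontrivial in the page and with contact framing equal to page framing. Composing the monodromy with the Dehn twist $t_K^{\pm1}$ along a component $K$ performs contact $(\mp1)$-surgery \cite{Et}.
\item[(F3)] Open books whose plane fields induce the same spin$^c$ structure have isotopic stabilizations, where both signs are allowed \cite{GG}.
\item[(F4)] Let $Z$ be a $4$-dimensional cobordism built on $\partial_-Z$ from $1$- and $2$-handles. Let $J$ be an almost complex structure whose complex tangencies along $\partial_-Z$ form an overtwisted contact structure. Then $J$ is homotopic rel $\partial_-Z$ to one compatible with a flexible Weinstein structure \cite[Theorem 5.1]{CE}. Flexibility means that the Legendrian attaching links have overtwisted complements, so $\partial_+Z$ is overtwisted.
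\end{itemize}

\subsection{Fillings and caps. }
These are the convex and concave pieces of \cite[\S2]{GK}. A \emph{filling} is a fibration $W\to D^2$ with finitely many nodes and cone points, whose regular fiber $P$ is connected with nonempty boundary. It induces an open book on $\partial W$ with page $P$. Attaching a $1$-handle to the fiber, and then adding a node whose vanishing cycle crosses this handle once, leaves $W$ unchanged and stabilizes the open book with the sign of the node. So a filling can realize every stabilization of its open book. Every open book on $S^3$ is induced by a filling of the ball with one cone point, namely the part $\{r\leq1,\ |\kappa\theta|\leq\epsilon\}$ of the model above.

A \emph{cap} is a compact $4$-manifold $V$ with a map $f\colon V\setminus B\to S^2$, having base points and nodes in its interior, and a disk $D\subset S^2$ free of critical values, such that:
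\begin{itemize}
\item the fibers over $S^2\setminus \Int D$ are closed connected surfaces;
\item the fiber over a point of $\partial D$ splits along circles as $\Sigma=P\cup Q$, with $B\subset\Int Q$, and the fibers over $\Int D$ form a trivial family of copies of $Q$;
\item $\partial V$ is the union of $\partial Q\times D$ and a $P$-bundle over $\partial D$.
\end{itemize}
Thus $-\partial V$ has an open book with page $P$. If $X=V\cup W$ is the union of a cap and a filling whose open books are isotopic, the two maps glue to a pencil on $X$. Formula \eqref{adj} holds for caps. The complex tangencies along the boundary of a cap are those of any filling glued to it, and they represent the plane field of the open book.

A cap is \emph{positive} if its nodes and base points are positive. It is \emph{allowable} if its closed fibers satisfy the condition given for pencils. It is \emph{good} if it is positive and allowable, has at least two base points, and $Q$ is connected.

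A \emph{standard cap} is a positive cap without nodes in which $Q$ consists of $n\geq 2$ disks, each containing one base point. Its total space is the disk bundle of Euler number $n$ over $\Sigma$. Blowing up $B$ turns it into $\Sigma\times D^2$ with $(-1)$-framed $2$-handles attached along $B\times S^1$. So it is determined by $(\Sigma,B)$, and every orientation preserving diffeomorphism of $(\Sigma,B)$ is induced, up to isotopy, by an automorphism of the cap.

In a positive cap $V$ with $n\geq2$ base points, the fibers over a small round disk of regular values outside $D$, together with small balls around $B$, form a standard cap $\nu\Sigma$. If $V$ is good, the cobordism $V\setminus\Int\nu\Sigma$ is built on $\partial V$ from $1$-handles, which enlarge $P$ to $\Sigma\setminus\nu B$, and a $2$-handle for each node. Turning it over, we see that
\begin{equation}\label{handles}
\text{a good cap is obtained from $\nu\Sigma$ by attaching $2$- and $3$-handles.}
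\end{equation}

\section{Topology of caps}\label{topology}

We begin with two ways of moving a node across the boundary of a cap.

\begin{lemma}\label{carve}
Let $V$ be a cap with open book $\OB=(P,\phi)$.
\begin{enumerate}
\item[(a)] Suppose that the vanishing cycle $\gamma\subset\Sigma\setminus B$ of some node, taken along a path to $\partial D$, meets $P$ in a single arc $a$. Then $V$ is also a cap for the stabilization of $\OB$ along $a$, with the sign of the node. The closed fibers of the new cap are closed fibers of the old one, and $Q$ is cut along $\gamma$.
\item[(b)] Attach a $2$-handle to $V$ along a simple closed curve $K\subset P$, with framing $+1$ relative to the page in $-\partial V$. The result is a cap with the same $\Sigma$ and $Q$, one more positive node, and open book $(P,\phi\, t_K^{-1})$. It is good if $V$ is good and $K$ is homologically nontrivial in $P$.
\end{enumerate}
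\end{lemma}

\begin{proof}
(a) Perturb $f$ so that the node is alone in its fiber. Enlarge $D$ along the path to include its critical value, and enlarge $P$ to $P\cup\nu\gamma$. The complement of this subsurface still forms a trivial family over the larger disk, so deleting the rest of the part of $V$ over that disk leaves a cap. The deleted part is a collar of $\partial V$ with a $1$-handle and a Lefschetz $2$-handle running over it once. This is the product cobordism that defines the stabilization.

(b) In $\partial V$ the framing is $-1$, so this is a Lefschetz handle attached to the part of $V$ over $S^2\setminus\Int D$. It misses $Q$. If $K$ is homologically nontrivial in $P$, each component of $P\setminus K$ meets $\partial Q$, which gives the last claim.
\end{proof}

To stabilize a cap along a given arc, we therefore need a node with a prescribed vanishing cycle. We produce one in two ways.

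\subsection{Doubling the degree. }
We first put a second cap structure on a standard cap, by pulling back a pencil of conics.

\begin{lemma}\label{conics}
Let $(N,f_1)$ be a standard cap with fiber $\Sigma$ and $n\geq2$ base points. There is a good cap structure $f_2$ on $N$ which equals $f_1$ near $\partial N$, has $4n$ base points, and whose fiber has class $2[\Sigma]$ and Euler characteristic $2\chi(\Sigma)-2n$. One of its vanishing cycles meets the page in a single arc, which joins two distinct boundary components.
\end{lemma}

\begin{proof}
Let $(x,y)$ be affine coordinates on $\CP^2$. The slope $y/x$ makes $\CP^2\setminus\{0\}$ a line bundle of degree one over $\CP^1$. Choose a simple branched cover $u\colon\Sigma\to\CP^1$ of degree $n$ with branch values $\mu_1=1$ and $\mu_2,\dots,\mu_m$, where $\mu_k^2=k\sqrt{-1}$ for $k\geq2$. Pulling back the line bundle gives an $n$-fold cover $\pi\colon Z\to\CP^2\setminus\{0\}$, simply branched along the lines $\ell_k=\{y=\mu_kx\}$. For $0<\eta\ll\rho\ll1$, put
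\[ H=\{|x|\leq\eta,\ |y|\leq\rho\},\qquad N=\pi^{-1}(\CP^2\setminus\Int H). \]
The pencil of lines $t=x$ pulls back to a standard cap $f_1$ on $N$, with $D=\{|t|\leq\eta\}$, and we take this as our model. The page over $t=-\eta$ is $P=\pi^{-1}\{x=-\eta,\ |y|\leq\rho\}$. The cover is trivial over the boundary circle of this disk, so the boundary components of $P$ correspond to the sheets.

Now consider the pencil of conics
\[ \psi(x,y)=\frac{x+y^2}{1+x^2}. \]
Its four base points have slopes with $\mu^2=\pm\sqrt{-1}$. Its three nodes are $(\pm1,0)$ and the point at infinity on the $y$-axis, with critical values $\pm\frac12$ and $\infty$. None of these seven points lies on a line $\ell_k$. The restriction $\psi|_{\ell_k}$ has degree two, and its critical values are the two roots of
\begin{equation}\label{crit}
4t^2-4\mu_k^2t-1=0 .
\end{equation}
Hence $\psi\circ\pi$ has $4n$ base points and only positive nodes. The nodes lie over those of $\psi$, and at the ramification point over each critical point of $\psi|_{\ell_k}$, where the map has the form $t_0+z^2+w^2$. Each irreducible component of a singular fiber maps onto a line or conic, so it contains a base point. A general fiber is a double cover of $\Sigma$ branched at $2n$ points.

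Since $\psi-x$ vanishes to second order at the origin, we may replace $\psi$ by $x+\beta\,(\psi-x)$, where $\beta$ is a real radial cutoff which is $0$ on the ball of radius $2\rho$ and $1$ outside the ball of radius $3\rho$. The differential changes by $O(\rho)$. So no critical point is created, either for $\psi$ or for its restriction to any $\ell_k$, and the singular fibers are untouched. Keep the name $\psi$ and set $f_2=\psi\circ\pi$. This is a positive allowable cap, equal to $f_1$ near $\partial N$. The conic $x+y^2=0$ passes through the origin and projects isomorphically to the line of slopes. Therefore the surface $Q$ of $f_2$ is $\Sigma$ with $n$ disks removed, and $f_2$ is good.

It remains to find the vanishing cycle. By \eqref{crit}, the only critical value in $[t_*,0)$ is $t_*=\frac12(1-\sqrt2)$, which comes from $\ell_1$. For $-\frac12<t<0$ the real points of $\psi^{-1}(t)$ form nested ovals around $(-1,0)$, and they first touch the line $y=x$ at $t=t_*$. For $t_*\leq t\leq-\eta$, let $A_t$ be the part of the oval in the half plane $y\leq x$. This is an arc with both ends on $\ell_1$, which shrinks to a point at $t_*$. It misses the other lines $\ell_k$, since they meet $\R^2$ only at the origin. Thus the two lifts of $A_t$ that meet over $\ell_1$ form a circle, and these circles sweep out the thimble of the node over $t_*$. Finally,
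\[ A_{-\eta}\cap H=\{x=-\eta,\ -\rho\leq y\leq-\eta\} \]
is a segment with one end on $\ell_1$. So the vanishing cycle meets $P$ in one arc, whose ends lie on different sheets.
\end{proof}

\begin{proposition}\label{double}
Let $V$ be a good or a standard cap, with open book $\OB$, fiber $\Sigma$ and $n$ base points.
\begin{enumerate}
\item[(a)] $V$ has a good cap structure with open book $\OB$ and $4n$ base points, whose fiber has class $2[\Sigma]$ and Euler characteristic $2\chi(\Sigma)-2n$. We call this \emph{doubling}.
\item[(b)] If $V$ is good, every positive stabilization of $\OB$ is the open book of a good cap structure on $V$, whose fiber results from $\Sigma$ by finitely many doublings.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Identify a standard cap $\nu\Sigma\subset V$ with the model $(N,f_1)$, and replace $f_1$ by $f_2$ there. Let $Q_2$ be the connected surface $Q$ of $f_2$. Every new fiber is either a closed fiber of $f_2$, or an old fiber in which the disks around $B$ have been replaced by $Q_2$. So the new cap is allowable, and its surface $Q'=(Q\setminus\nu B)\cup Q_2$ is connected.

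(b) It suffices to stabilize once, along an arc $a\subset P$. Since $Q$ is connected, $a$ extends by two disjoint arcs in $Q$ to an arc $\alpha$ joining two distinct base points and missing the others. Transport $\alpha$ along a path of regular values from $\partial D$ to the page $\Sigma\setminus\nu B$ of the standard cap. Any two arcs in this page which join distinct boundary components are related by an orientation preserving diffeomorphism. So in (a) we may choose the identification with the model so that $\alpha$ becomes the arc of Lemma \ref{conics}. The doubled cap then has a positive node whose vanishing cycle $\gamma$ meets $P$ exactly in $a$, and Lemma \ref{carve}(a) applies.

A connected surface stays connected when it is cut along an arc joining distinct boundary components. Apply this to the two arcs of $\gamma$ in $Q\setminus\nu B$ and to its arc in $Q_2$. It follows that $Q'\setminus\gamma$ is connected, so the new cap is good.
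\end{proof}

Note that doubling multiplies $d_c(\Sigma)$ by two, for every $c$.

\subsection{Canceling base points. }
Remove small balls around a positive and a negative base point, and identify the boundary spheres by means of the charts. The result is oriented and $f$ descends to it. The two base points disappear, and each fiber acquires a tube joining them. We call this the \emph{sum} at the two base points. If they lie in different manifolds, the sum is a connected sum. If they lie in the same manifold, it adds a summand $S^1\times S^3$, which we now remove.

\begin{lemma}\label{cancel}
In a pencil or a cap, let $\alpha$ be an embedded arc in a regular closed fiber (over a point outside $D$) which joins a positive base point to a negative one and misses the others. Then $f$ can be changed inside a small ball around $\alpha$ with the following effect. The two base points disappear and the fiber acquires a tube joining them. One positive and one negative node appear, and both have as vanishing cycle the curve $\gamma$ that closes up $\alpha$ across the tube. The fiber class is unchanged.
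\end{lemma}

\begin{proof}
Let $U$ be a small ball around $\alpha$, and take the sum at the two base points. Then $\gamma$ meets the sphere of the sum transversely once. It has a neighborhood $A\times\Delta\cong S^1\times B^3$, where $A$ is an annulus in the fiber and $\Delta$ is a small disk in the base. Replace this by the filling with fiber $A$ and two nodes of opposite signs along the core. The boundary monodromy is $t_\gamma t_\gamma^{-1}=1$, so $f$ extends.

The first node turns $A\times\Delta$ into $B^4$, and the second adds a $0$-framed $2$-handle along an unknot. So the new piece is $S^2\times D^2$, and we have performed surgery on $\gamma$ with some framing. The sum and this surgery are the effects of a canceling pair of $5$-dimensional $1$- and $2$-handles. Hence $U$ is unchanged, relative to its boundary. The fiber class is $f^*[S^2]$, and it is determined by its restriction to the complement of $U$.
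\end{proof}

\begin{proposition}\label{mixed}
Let $V$ be a cap with $Q$ connected and with base points of both signs. Then the stabilization of its open book along any arc, with either sign, is realized by a cap structure on $V$ with $Q$ connected, the same fiber class, and one base point fewer of each sign.
\end{proposition}

\begin{proof}
Extend the arc through $Q$ to an arc $\alpha$ joining two base points of opposite signs, and move it to a nearby fiber outside $D$. Apply Lemma \ref{cancel}, and then Lemma \ref{carve}(a) to the new node of the required sign. The part of $\gamma$ in $Q$ crosses a meridian of the tube once, so it does not separate $Q$.
\end{proof}

\section{Constructions of pencils and fibrations}\label{constructions}

\subsection{Preparing the two pieces. }
The convex piece is handled much as in \cite{EF,GK}.

\begin{lemma}\label{fill}
Let $W$ be built from one $0$-handle $W_0$ and from $1$- and $2$-handles, and let $J$ be an almost complex structure on $W\setminus\Int W_0$. Suppose that $W_0$ is a filling whose open book supports an overtwisted contact structure homotopic to the complex tangencies along $\partial W_0$. Then $W$ is a filling, obtained from $W_0$ by attaching $1$-handles to the fiber and adding positive nodes with homologically nontrivial vanishing cycles. Its open book supports an overtwisted contact structure homotopic to the complex tangencies along $\partial W$.
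\end{lemma}

\begin{proof}
Homotope $J$ so that (F4) applies to $W\setminus\Int W_0$. Realize the Weinstein $1$-handles by $1$-handles attached to the fiber. By (F2), after positive stabilizations the Legendrian attaching link lies on a page. The Weinstein $2$-handles are then positive Lefschetz handles, and the final open book supports the contact structure at the top of the Weinstein cobordism.
\end{proof}

Call a connected submanifold $V\subset X$ of codimension zero \emph{full} if $X$ is obtained from it by attaching handles of index at least two. Its complement is then built from one $0$-handle and from $1$- and $2$-handles. Adding a \emph{local tube} to a surface means taking its connected sum with an unknotted torus.

\begin{lemma}\label{tubes}
Let $A\subset X$ be a connected surface, or two disjoint connected surfaces joined by an arc. Suppose that $X$ is built from $\nu A$ with no $0$-handles and with $r$ handles of index one. Then $\nu A$ becomes full after $r$ tubes are added to one of the surfaces. It stays full when local tubes are added.
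\end{lemma}

\begin{proof}
Slide the feet of each $1$-handle so that its core extends to an arc $\beta$ with both ends on the chosen surface $F$. Let $F_\beta$ be the oriented surface obtained by tubing along $\beta$. A regular neighborhood of $F\cup\beta$ is also a regular neighborhood of the union of $F_\beta$ and a meridian disk of the tube. So it is $\nu F_\beta$ with a $2$-handle attached, and the $1$-handle has been traded for a $2$-handle. For a local tube, first introduce a canceling pair of $1$- and $2$-handles.
\end{proof}

The next lemma will provide an overtwisted boundary for a positive cap.

\begin{lemma}\label{disk}
Suppose that $\nu F_0$ is full, and let $F$ be $F_0$ with a local tube added. There is a knot $K\subset\partial\nu F$, lying over a nonseparating simple closed curve of $F$, with the following property. For every framing of $K$, the result of attaching a $2$-handle to $\nu F$ along $K$ embeds in $X$ as a full submanifold, with the zero section going to $F$.
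\end{lemma}

\begin{proof}
In a ball $B^3\times[-1,1]$, the surface $F_0$ is an equatorial disk of $B^3\times 0$, and $F$ is a standard punctured torus $T\subset B^3\times0$. Write $\nu F$ there as $T\times[-\epsilon,\epsilon]^2$, the last factor being vertical. Let $\gamma_m\subset T$ be the $(1,m)$ curve, and let $K_m\subset\partial\nu F$ be its copy at height $\epsilon$. It is unknotted in $B^3\times\epsilon$, so it bounds a boundary parallel disk $D_m$ above that level. The framing induced by $D_m$ differs from the framing induced by $T$ by $\pm m$, with a sign independent of $m$. A power of the Dehn twist about the $(0,1)$ curve, times the identity of $[-\epsilon,\epsilon]^2$, extends to a diffeomorphism of $\nu F$. It takes $K=K_0$ to $K_m$ and preserves the framing induced by $T$. Hence the manifolds $\nu F\cup\nu D_m$ realize all framings of $K$.

To see that $\nu F\cup\nu D_m$ is full, attach $2$-handles along the two standard compressing disks of $T$ in $B^3\times0$. They miss $D_m$, and they turn $\nu F$ into a copy of $\nu F_0$. Relative to this copy, $\nu D_m$ is a trivial $2$-handle, which is canceled by a $3$-handle in $X$. What we have then is isotopic to $\nu F_0$, which is full.
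\end{proof}

\subsection{Pencils. }

\begin{theorem}\label{pencil}
Let $c$ be the Chern class of a spin$^c$ structure $\s$ on $X$, and let $F\subset X$ be a connected surface with $F^2>0$ and $d_c(F)>0$. Then $X$ admits an allowable pencil with positive base points and fiber class a positive multiple of $[F]$, whose critical points are positive nodes and one cone point. If $q(c)\geq1$, there is also such a pencil with exactly $q(c)$ negative nodes in place of the cone point.
\end{theorem}

\begin{proof}
\emph{Step 1: the surface.} If $F^2=1$, replace $F$ by the smoothing of two copies that meet once. This doubles $d_c$, so we may assume $F^2\geq2$. Build $X$ from $\nu F$ with no $0$-handles and with $r$ handles of index one. Double the standard cap on $\nu F$ a total of $j$ times, and call the fiber $F_j$. By \eqref{handles}, $X$ is built from $\nu F_j$ with the same number $r$ of $1$-handles, while $d_c(F_j)=2^jd_c(F)$. Each tube lowers $d_c$ by two. So for large $j$, Lemma \ref{tubes} gives a surface of class $2^j[F]$ with full neighborhood and $d_c=2$. Add one more local tube to get a surface $F'$ with $d_c(F')=0$, and let $K$ be the knot of Lemma \ref{disk}.

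\emph{Step 2: the cap.} Double the standard cap on $\nu F'$ to make it good. In the contact structure supported by its open book, choose a Legendrian knot $K'$ isotopic to $K$, and let $K''$ be a Legendrian stabilization of $K'$. By (F2) and Proposition \ref{double}(b), we may assume that $K''$ lies on a page. Attach a $2$-handle along $K''$ as in Lemma \ref{carve}(b). We obtain a good cap $V$, whose open book supports the contact $(+1)$-surgery $\xi_V$ on $K''$.

This contact structure is overtwisted. Indeed, the surgery takes place along the core of a standard neighborhood of $K'$, and its slope is the contact framing of $K'$. So a Legendrian divide on the boundary of that neighborhood bounds an overtwisted disk. By Lemma \ref{disk} we may regard $V$ as a full submanifold of $X$. Let $W$ be the closure of its complement, with $0$-handle $W_0$.

\emph{Step 3: the filling.} Up to homotopy, $V$ is $F'$ with a disk attached along a nonseparating curve. So evaluation on $F'$ is an isomorphism $H^2(V;\Z)\to\Z$. The fiber $\Sigma$ of the cap comes from $F'$ by doublings, so $d_c(\Sigma)=0$. By \eqref{adj} this says that $c\cdot\Sigma=c_f\cdot\Sigma$. Hence $\s|_V=\s_f$.

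The almost complex structure of the cap thus corresponds to a nowhere zero section of the positive spinor bundle of $\s$ over $V$. Since $S^3$ is $2$-connected, the section extends without zeros over $X\setminus\Int W_0$. We get an almost complex structure $J$ there, with $c_1(J)=c$. By Gompf's formula \cite{Go}, its complex tangencies along $\partial W_0$ have $d_3=q(c)-\frac12$.

Take an open book supporting the overtwisted structure on $\partial W_0$ in this homotopy class, and make $W_0$ a filling with one cone point. If $q(c)\geq1$, we may instead use the boundary sum of $q(c)$ negative Hopf bands, and make $W_0$ a filling with $q(c)$ negative nodes. In either case, Lemma \ref{fill} makes $W$ a filling whose open book supports an overtwisted structure homotopic to $\xi_V$.

\emph{Step 4: the gluing.} By (F1) the two contact structures on $\partial W=-\partial V$ are isotopic, so by (F2) the two open books have isotopic positive stabilizations. Realize these on $W$ by positive nodes, and on $V$ by Proposition \ref{double}(b). Gluing gives a pencil on $X$ with the stated singularities and fiber class. In each fiber of $W$, every component of the complement of the critical points reaches the boundary. Since the cap is good, the pencil is allowable.
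\end{proof}

\subsection{Fibrations. }

\begin{theorem}\label{fibration}
A closed oriented $4$-manifold $X$ admits an achiral Lefschetz fibration of genus at least two over $S^2$ if and only if its intersection form is indefinite. In that case, for every nontorsion class $h\in H_2(X;\Z)$ with $h^2=0$, there is such a fibration whose fiber represents a positive multiple of $h$ and whose vanishing cycles are all nonseparating.
\end{theorem}

\begin{proof}
If the fiber $\Sigma$ has genus at least two, then $c_f\cdot\Sigma\neq0$ by \eqref{adj}. So $[\Sigma]$ is a nontorsion class of square zero, and the form is indefinite. Conversely, an indefinite unimodular form has a nontorsion class $h$ of square zero. Fix one.

\emph{Step 1: the two pieces.} Choose $s_0$ with $s_0\cdot h>0$, and put $s=2(s_0\cdot h)s_0-(s_0^2)h$. Then $s^2=0$ and $n=2s\cdot h\geq2$. The classes $h+s$ and $h-s$ are orthogonal, with squares $n$ and $-n$. Represent them by connected surfaces $F_+$ and $F_-$, made disjoint by tubing. Join these by an arc, and let $V\cong\nu F_+\natural\,\nu F_-$ be a neighborhood of the union. By Lemma \ref{tubes} we may assume that $V$ is full. Let $W$ be the closure of its complement.

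Let $\s$ be a spin$^c$ structure on $X$, with Chern class $c$. Adding local tubes, we arrange that $c\cdot F_\pm\equiv\chi(F_\pm)+n\pmod{2n}$. Twisting $\s$ by multiples of $[F_+]$ and $[F_-]$, we then arrange that
\[ c\cdot F_+=\chi(F_+)+n,\qquad c\cdot F_-=\chi(F_-)-3n . \]
Give $\nu F_+$ the standard cap structure, and give $\nu F_-$ the mirror image of a standard cap, which has $n$ negative base points. Call their open books $\OB_\pm$. By \eqref{adj}, $\s$ restricts to the spin$^c$ structures of these two caps. Hence the connected sum $\OB=\OB_+\#\OB_-$ is an open book on $\partial W$ whose plane field induces $\s|_{\partial W}$.

\emph{Step 2: the filling.} Make the $0$-handle $W_0$ a filling with annulus fiber and one negative node. The associated nowhere zero spinor along $\partial W_0$ extends without zeros over the $1$- and $2$-handles of $W$, as a section of the positive spinor bundle of $\s$. Lemma \ref{fill} now makes $W$ an achiral filling whose open book also induces $\s|_{\partial W}$. By (F3), after stabilizing the filling we may assume that its open book is obtained from $\OB$ by plumbing some number $r$ of Hopf bands.

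\emph{Step 3: the cap.} Choose $j\geq1$ with $4^jn>r$. Double the cap on $\nu F_+$ a total of $j$ times, and do the mirror operation on $\nu F_-$. The open books are still $\OB_\pm$. The new fibers $\Sigma_\pm$ represent $2^j[F_\pm]$, each has $4^jn$ base points, and both surfaces $Q_\pm$ are connected.

Take the sum of the two caps at one pair of base points. This is a cap on the interior connected sum $\nu F_+\#\,\nu F_-$, with two boundary components. Choose a band in $Q_+\#Q_-$ which runs from $\partial Q_+$ to $\partial Q_-$, passes once through the tube, and misses the base points. Delete the product of this band with $D$. This removes a neighborhood of an arc which joins the two boundary components and crosses the connected sum sphere once. What remains is the boundary sum $V$, and its open book is the connected sum $\OB$, whatever the value of $j$. The surface $Q$ is connected, and there are $4^jn-1\geq r$ base points of each sign.

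\emph{Step 4: the gluing.} Apply Proposition \ref{mixed} $r$ times, and glue the cap to $W$. We obtain an achiral pencil on $X$ with fiber class $2^j([F_+]+[F_-])=2^{j+1}h$ and with equally many base points of each sign. Cancel them in pairs by Lemma \ref{cancel}. The result is a fibration. Its fiber consists of $\Sigma_+$ and $\Sigma_-$ joined by $4^jn$ tubes, so its genus is at least two.

Finally, each side of a vanishing cycle in $\Sigma_\pm$ contained a base point, and has been tubed to $\Sigma_\mp$. The cycles created by Lemma \ref{cancel} cross a tube once. The cycles of the filling are homologically nontrivial in $P$, and $Q$ is connected. So none of the vanishing cycles separates.
\end{proof}

\section{Near-symplectic $4$-manifolds}\label{applications}

We first adapt the construction of Thurston and Gompf \cite[\S10.2]{GS} to cone points.

\begin{proposition}\label{forms}
Let $f$ be an allowable pencil on $X$ whose base points and nodes are positive. Then the fiber class is represented by a smooth closed $2$-form $\omega$ which vanishes at the cone points, satisfies $\omega^2>0$ elsewhere, and is positive on the fibers away from the critical points.
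\end{proposition}

\begin{proof}
Let $\tau$ be the Fubini--Study form on $S^2$ of area one. Let $\alpha_0$ be the standard scale invariant $1$-form on $\C^2\setminus\{0\}$, normalized so that $d\alpha_0$ is the pullback of $\tau$. It has integral one on each Hopf circle. For a cone point, choose a contact form $\alpha$ on $S^3$ with $d\varphi\wedge d\alpha>0$ off the binding, and with $\alpha\wedge R\,dR\wedge d\varphi$ nonnegative everywhere and positive near the binding. In polar coordinates on small balls of radius $r_0<1$, set
\[ \lambda=(r^2-1)\alpha_0,\qquad \lambda=\delta r^2\alpha_0,\qquad \lambda=\delta\kappa(r)\alpha \]
at base points, nodes and cone points respectively, where $\delta>0$ is small. In each case $d\lambda$ is positive on the fibers. At a cone point this holds because the wedge product of $d(\kappa\alpha)$ with the pullback of the area form of $\C$ is
\[ \kappa^2\kappa'\,dr\wedge\bigl(R^2\,d\varphi\wedge d\alpha+\alpha\wedge R\,dR\wedge d\varphi\bigr)>0 . \]
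Near a node $d\lambda$ is symplectic. Near a cone point it is symplectic except at the point itself.

Fix a fiber, and remove from it the balls around the base points and around the critical points that lie on it. Each remaining component has a boundary circle at a base point, which contributes $1-r_0^2$ to the boundary integral of $\lambda$. The circles at critical points contribute $O(\delta)$. So for small $\delta$, the form $\lambda$ extends over the fiber with $d\lambda>0$. It then extends to the preimage of a neighborhood of the value, with $d\lambda$ positive on the fibers. Patch finitely many such extensions by a partition of unity on $S^2$ which is locally constant near the critical values. This gives a $1$-form $\lambda$ on $X\setminus B$, with $d\lambda$ positive on the fibers and with the prescribed germs.

Put $\omega=f^*\tau+\epsilon\,d\lambda$, so that $\omega^2=2\epsilon f^*\tau\wedge d\lambda+\epsilon^2(d\lambda)^2$. Near a critical point both terms are nonnegative, and the second is positive except at a cone point, where $\omega=0$. Away from the base points and critical points, the first term is positive, and it dominates for small $\epsilon$. Near a base point $\omega=d(v\alpha_0)$ with $v=1-\epsilon+\epsilon r^2$. Inside the ball, replace $v$ by a function with $v'>0$ that equals $r^2$ near $0$. Then $\omega$ extends symplectically over $B$ and is still positive on the fibers. It differs from $f^*\tau$ by an exact form on $X\setminus B$, so it represents the fiber class.
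\end{proof}

\begin{theorem}\label{main}
Let $X$ be a closed oriented $4$-manifold, and let $h\in H^2(X;\mathbb{Q})$ satisfy $h^2>0$. For instance, $h$ may be any rational class of a near-symplectic form.
\begin{enumerate}
\item[(a)] There is a pencil on $X$, with positive base points and fiber class a positive multiple of $h$, whose critical points are positive nodes and a single cone point $p$. The class $h$ is represented by a smooth closed $2$-form which vanishes at $p$, is symplectic on $X\setminus\{p\}$, and makes the fibers symplectic away from the critical points.
\item[(b)] If $b^->0$, there is an allowable achiral Lefschetz pencil on $X$ with positive base points and fiber class a positive multiple of $h$. If $b_2\geq3$, the number of its negative nodes can be any $q\geq1$ with $q\equiv1-b_1+b^+\pmod2$. If $b_2=2$ and $b_1\leq1$, it can be $2-b_1$.
\end{enumerate}
\end{theorem}

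\begin{proof}
Rescale $h$ to be integral, and represent it by a connected surface $F$. Then $d_c(F)>0$ whenever $c\cdot h$ is sufficiently negative. Recall that every characteristic vector of $H^2(X;\Z)/\text{torsion}$ lifts to the Chern class of a spin$^c$ structure. Fix one such class $c_0$.

For (a), take $c=c_0-2Nh$ with $N$ large, and apply Theorem \ref{pencil} and Proposition \ref{forms}.

For (b), choose an integral class $v$ with $v\cdot h=0$ and $v^2<0$. The class $c=c_0-2Nh+2Mv$ has $d_c(F)>0$ and $q(c)\geq1$ for $M\gg N\gg0$, so Theorem \ref{pencil} applies. To prescribe $q$, it suffices to find characteristic vectors $c$ with $q(c)=q$ and $|c\cdot h|$ unbounded, since we may replace $c$ by $-c$.

Suppose that $b_2\geq3$. By the classification of indefinite unimodular forms, the form is the sum of a hyperbolic plane, with standard basis $u,u'$, and a lattice $\Lambda\neq0$. The parity of $q$ says that $m=2\eu+3\sigma-4q$ is congruent to $\sigma$ modulo $8$. So for every characteristic $w\in\Lambda$, the vector
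\[ c=\tfrac14(m-w^2)\,u+2u'+w \]
is characteristic and has square $m$. Now $c\cdot h$ is a polynomial in $w$. It could be constant only if $u\cdot h=0$ and $h\perp\Lambda$, which would give $h^2=0$. Hence it is unbounded.

If $b_2=2$, there are characteristic vectors that are arbitrarily large multiples of a fixed nonzero isotropic vector $u$, and $u\cdot h\neq0$. They have $q(c)=\eu/2=2-b_1$.
\end{proof}

The count in (b) is sharp. By \eqref{hopf} the parity of $q$ is forced, and a pencil with positive base points and $q=0$ makes $X$ symplectic \cite[\S10.2]{GS}. Thus on a nonsymplectic indefinite manifold with $b_2\geq3$, the least number of negative nodes in such a pencil is one if $b^+-b_1$ is even, and two if it is odd. Note also that every near-symplectic $4$-manifold is indefinite after a single blow-up.

\begin{remark}
Simplified broken pencils can be recovered from (b) by known moves \cite{L}, \cite[\S3]{BS}. Wrinkle each negative node into a fold circle with three cusps. Merge these circles along a tree of arcs, which is possible because the fibers are connected, and trade each remaining cusp for a positive node. The result is a broken Lefschetz pencil with connected fibers and one round circle with embedded image, and it agrees with the achiral pencil outside a ball. Pushing the nodes to the higher side \cite[Lemma 2.5]{B1} makes it simplified. A compatible near-symplectic form in the class $h$ is supplied by \cite[Theorem 3]{ADK} and the remark following it.
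\end{remark}

For definite manifolds the cone point cannot always be traded for nodes. The next theorem says exactly when an achiral pencil of the above kind exists.

\begin{theorem}\label{criterion}
Let $q\geq1$. A closed oriented $4$-manifold $X$ admits an achiral Lefschetz pencil with exactly $q$ negative nodes and a nonempty base locus consisting of positive points if and only if there are a spin$^c$ structure with Chern class $c$ and a connected embedded surface $F$ such that
\[ c^2=2\eu+3\sigma-4q,\qquad F^2>0,\qquad 2g(F)-2<F^2-c\cdot F . \]
\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{pencil}. Conversely, let $f$ be such a pencil, with $n$ base points and regular fiber $\Sigma$. Put $c=c_f$, which has the required square by \eqref{hopf}. We may assume that some fiber $\Sigma_0$ has a negative node as its only critical point. Take the union of $\Sigma_0$ and two regular fibers $\Sigma_1,\Sigma_2$, and perturb it near the base points. We get an immersed surface with one negative and $3n$ positive double points, whose normalization has Euler characteristic $3\chi(\Sigma)+2$.

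In the normalization of $\Sigma_0$, choose an arc from a preimage of the node to a point of intersection with $\Sigma_1$, avoiding the other double points. The two double points at its ends have opposite signs, so one oriented tube along the arc removes both. Smooth the remaining $3n-1$ double points. The resulting surface $F$ is connected, because the component containing the arc still met $\Sigma_2$. It represents $3[\Sigma]$, and $\chi(F)=3\chi(\Sigma)-6n+2$. By \eqref{adj}, $F^2=9n$ and $c\cdot F=3\chi(\Sigma)+3n$. Hence $d_c(F)=2>0$.
\end{proof}

\begin{example}\label{fake}
Let $M$ be a fake projective plane \cite{Mu}, and put $X=M\#S^1\times S^3$. This manifold is positive definite, with $1-b_1+b_2=1$, so it satisfies the inequality of Gompf and Stipsicz. We claim that it has no achiral Lefschetz pencil or fibration over $S^2$, even with negative base points allowed.

Suppose that $f$ is one, with fiber $\Sigma$ of genus $g$. Let $H$ generate $H^2$ modulo torsion, with $K_M=3H$, and write $[\Sigma]=\pm kH$ modulo torsion, with $k\geq0$. By \eqref{hopf}, $c_f^2\leq5$, so $c_f=\pm H$ modulo torsion. Then \eqref{adj} gives
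\[ 2g-2\leq k^2+k . \]
If $k=0$, then $g\leq1$. But $\pi_1(\Sigma)$ surjects onto $\pi_1(X)$, which is not abelian.

If $k>0$, surgery on a circle disjoint from $\Sigma$ places $\Sigma$ in $M$. Smoothing $m$ copies of $\Sigma$ gives a surface with $-\chi=m(2g-2)+m(m-1)k^2$. For suitable large $m$, its class is, up to sign, a very ample multiple of $K_M$. So it is represented by a smooth complex curve, with $-\chi=m^2k^2+3mk$. This curve minimizes genus \cite{OS}. Hence $2g-2\geq k^2+3k$, a contradiction.
\end{example}

Two questions are left open by our methods. The first arises because doubling is our only source of base points.

\smallskip
\noindent\textbf{Question 1:} Can the fiber in Theorem \ref{fibration} be made to represent $h$ itself?

\smallskip
A projective line in a connected sum of copies of $\CP^2$ satisfies the criterion of Theorem \ref{criterion}, with $c=(1,\dots,1)$. A negative answer to the next question would therefore be an exotic manifold.

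\smallskip
\noindent\textbf{Question 2:} Does every simply connected positive definite $4$-manifold with $b_2>0$ satisfy the criterion of Theorem \ref{criterion} for some $q\geq1$?

\begin{thebibliography}{ADK}
\bibitem[AK]{AK} S. Akbulut and \c{C}. Karakurt, \emph{Every $4$-manifold is BLF}, J. G\"okova Geom. Topol. 2 (2008).
\bibitem[ADK]{ADK} D. Auroux, S. K. Donaldson and L. Katzarkov, \emph{Singular Lefschetz pencils}, Geom. Topol. 9 (2005), 1043--1114.
\bibitem[AuK]{AuK} D. Auroux and L. Katzarkov, \emph{A degree doubling formula for braid monodromies and Lefschetz pencils}, Pure Appl. Math. Q. 4 (2008).
\bibitem[B1]{B1} R. \.I. Baykur, \emph{Topology of broken Lefschetz fibrations and near-symplectic $4$-manifolds}, Pacific J. Math. 240 (2009). Numbering follows the arXiv version of January 2008.
\bibitem[B2]{B2} R. \.I. Baykur, \emph{Existence of broken Lefschetz fibrations}, Int. Math. Res. Not. (2008).
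\bibitem[BS]{BS} R. \.I. Baykur and O. Saeki, \emph{Simplifying indefinite fibrations on $4$-manifolds}, arXiv:1705.11169.
\bibitem[BHH]{BHH} J. Breen, K. Honda and Y. Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.
\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{Flexible Weinstein manifolds}, arXiv:1305.1635. See also Chapter 13 of \emph{From Stein to Weinstein and back}, AMS, 2012.
\bibitem[D]{D} S. K. Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. 53 (1999).
\bibitem[El]{El} Y. Eliashberg, \emph{Classification of overtwisted contact structures on $3$-manifolds}, Invent. Math. 98 (1989).
\bibitem[EM]{EM} Y. Eliashberg and E. Murphy, \emph{Making cobordisms symplectic}, arXiv:1504.06312.
\bibitem[Et]{Et} J. B. Etnyre, \emph{Lectures on open book decompositions and contact structures}, Clay Math. Proc. 5 (2006).
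\bibitem[EF]{EF} J. B. Etnyre and T. Fuller, \emph{Realizing $4$-manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006).
\bibitem[Fu]{Fu} L. Funar, \emph{Singular fibrations over surfaces}, arXiv:2202.07018.
\bibitem[GK]{GK} D. T. Gay and R. Kirby, \emph{Constructing Lefschetz-type fibrations on four-manifolds}, Geom. Topol. 11 (2007).
\bibitem[Gi]{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM 2002, Vol. II.
\bibitem[GG]{GG} E. Giroux and N. Goodman, \emph{On the stable equivalence of open books in three-manifolds}, Geom. Topol. 10 (2006).
\bibitem[Go]{Go} R. E. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).
\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, AMS, 1999.
\bibitem[KN]{KN} L. H. Kauffman and W. D. Neumann, \emph{Products of knots, branched fibrations and sums of singularities}, Topology 16 (1977).
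\bibitem[L]{L} Y. Lekili, \emph{Wrinkled fibrations on near-symplectic manifolds}, with an appendix by R. \.I. Baykur, Geom. Topol. 13 (2009).
\bibitem[Mu]{Mu} D. Mumford, \emph{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. 101 (1979).
\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. 151 (2000).
\bibitem[Sc]{Sc} A. Scorpan, \emph{Existence of foliations on $4$-manifolds}, Algebr. Geom. Topol. 3 (2003).
\bibitem[Sm]{Sm} I. Smith, \emph{Lefschetz pencils and divisors in moduli space}, Geom. Topol. 5 (2001).
\end{thebibliography}

\end{document}
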